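# Harnack Inequalities and Heat Kernel Estimates for Diffusions without Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heat kernel estimates for a diffusion with drift are usually obtained by perturbing a symmetric process, and Green function estimates are derived from them afterwards. We reverse this implication for arbitrary diffusions, assuming no symmetry, Dirichlet form or reference measure. On a length space, the elliptic Harnack inequality together with mean exit times of order $r^\beta$, $\beta>1$, is equivalent to the parabolic Harnack inequality, to two-sided sub-Gaussian heat kernel estimates relative to an invariant measure, and to two-sided Green function estimates. On the plane with a pole, where the parabolic Harnack inequality fails, we deduce that every diffusion with the Green function bounds of Brownian motion with varying dimension also has its short time heat kernel bounds.

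**AMS 2010 Mathematics Subject Classification**: Primary 60J60, 60J35; Secondary 31C05, 35K08, 60J45

**Keywords and phrases**: Non-symmetric diffusion, singular drift, Harnack inequality, heat kernel estimates, Green function, space of varying dimension

## 1 Introduction

Brownian motion with varying dimension (BMVD) was constructed by Chen and Lou [CL]. Its state space is $E=D_1\cup\{a^*\}\cup D_2$, where $D_1=(0,\infty)$, $D_2=\{x\in\mathbb R^2:|x|>\varepsilon\}$, and the boundaries of both pieces are collapsed to the point $a^*$. The measure $m_p$ is Lebesgue measure on $D_2$ and $p$ times Lebesgue measure on $D_1$. Let $\delta(x)$ be the distance to $a^*$, and let $d$ be the inner metric of each $D_k$. Put
$$q^\circ_\alpha(t,x,y)=t^{-k/2}\Big(1\wedge\frac{\delta(x)}{\sqrt t}\Big)\Big(1\wedge\frac{\delta(y)}{\sqrt t}\Big)e^{-\alpha d(x,y)^2/t}\qquad\text{for }x,y\in D_k,$$
with $q_\alpha^\circ=0$ for all other pairs, and
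$$q_\alpha(t,x,y)=q^\circ_\alpha(t,x,y)+t^{-1/2}e^{-\alpha(\delta(x)+\delta(y))^2/t}.$$
In this notation [CL, Theorem 1.3] reads as follows.

**Theorem 1.1.** *For each $T>0$ there is $C$ such that the transition density of BMVD with respect to $m_p$ satisfies*
$$C^{-1}q_C(t,x,y)\le p(t,x,y)\le Cq_{1/C}(t,x,y),\qquad 0<t\le T.\tag{1.1}$$

Lou [L] proved by Duhamel's principle that (1.1) persists under a class of integrable drifts, and obtained Green function estimates as a consequence. Other dimensions are treated in [O]. This leads to a general question: which non-symmetric diffusions have two-sided heat kernel estimates?

On Euclidean space there are many sufficient conditions. They cover $L^p$ drifts [A], Kato class drifts [Z, KS], divergence-free drifts in $BMO^{-1}$ [QX], and form-bounded drifts with controlled divergence [KSe]. Operators in non-divergence form are handled by a separate theory [KrS, Es]. On metric spaces, the results of [St, LS, Li] require the non-symmetric part to be dominated by a symmetric Dirichlet form.

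For symmetric processes there is a complete answer. The elliptic Harnack inequality and an exit time estimate are together equivalent to heat kernel bounds, to the parabolic Harnack inequality, and to Green function bounds. See Hebisch and Saloff-Coste [HS], Grigor'yan and Telcs [GT1, GT2], Barlow, Grigor'yan and Kumagai [BGK], and Grigor'yan and Hu [GH]. These works are the closest to ours. They start from a symmetrizing measure, get the on-diagonal lower bound from the Cauchy–Schwarz inequality, and control time derivatives by the spectral theorem. We prove the same equivalences for all diffusions.

Let $(M,d)$ be an unbounded separable length space which is a Borel subset of its completion. A *diffusion* $X$ on $M$ is a strong Markov process with continuous paths, infinite lifetime, and laws $\mathbb P_x$ that are Borel in $x$. We write $\tau_D$ for the exit time from an open set $D$, and $\sigma_F$ for the entrance time of a closed set $F$. The transition function is $P_t$, the one killed at $\tau_D$ is $P^D_t$, and $G_D=\int_0^\infty P_t^D\,dt$.

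**Definition 1.2.** A Borel function $u\ge0$ is *caloric* in $I\times D$ if
$$u(t,x)=\mathbb E_x\,u(t-s\wedge\tau_V,X_{s\wedge\tau_V})$$
whenever $[t-s,t]\subset I$, $V$ is open, and $x\in V\subset\overline V\subset D$. It is *harmonic* if it is also independent of $t$.

Fix $\beta>1$. Given a doubling measure $\mu$, put $V(x,r)=\mu(B(x,r))$. For a ball $B=B(x,r)$ let $aB=B(x,ar)$. Each of the following conditions is required for all balls, with uniform constants.

- **(E)** $\mathbb E_x\tau_{B(x,r)}\asymp r^\beta$.
- **(EHI)** $\sup_{\frac12B}h\le C\inf_{\frac12B}h$ for every bounded $h$ harmonic in $B$.
- **(PHI)** For every $u$ caloric in $(0,4r^\beta]\times B$,
$$\sup_{[r^\beta,2r^\beta]\times\frac12B}u\le C\inf_{[3r^\beta,4r^\beta]\times\frac12B}u.$$
- **(G)** For some fixed $\kappa\in(0,\frac14]$ and all $z\in\kappa B$,
$$G_B(z,dy)\asymp\Big(\int_{d(z,y)}^r\frac{s^{\beta-1}\,ds}{V(z,s)}\Big)\mu(dy)\quad\text{on }\kappa B.$$

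We say that **(HK)** holds if, for all $t>0$ and $x\in M$,
$$\frac{c\,e^{-C(d(x,y)^\beta/t)^{1/(\beta-1)}}}{V(x,t^{1/\beta})}\,\mu(dy)\le P_t(x,dy)\le\frac{C\,e^{-c(d(x,y)^\beta/t)^{1/(\beta-1)}}}{V(x,t^{1/\beta})}\,\mu(dy).$$

Our main result is the following.

**Theorem 1.3.** *For every diffusion on $M$ the following are equivalent:*

*(a) (EHI) and (E) hold;*

*(b) (PHI) holds;*

*(c) (HK) holds for some doubling measure;*

*(d) (G) holds for some doubling measure.*

*In this case $X$ has a nonzero invariant measure $m$ that is finite on balls, and it is unique up to a constant factor. The measure $m$ is doubling, and (HK) holds with $\mu=m$. Moreover, for each fixed doubling measure $\mu$, (HK) and (G) are equivalent.*

The restriction $\beta>1$ is needed. Uniform motion on $\mathbb R$ satisfies (EHI) and (E) with $\beta=1$, but not (PHI). Normalizing the heat kernel by an invariant measure goes back to Escauriaza [Es], who treated uniformly elliptic operators in non-divergence form.

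**Corollary 1.4.** *(i) The conditions of Theorem 1.3 are preserved when $X$ is time changed by a Borel function bounded above and away from zero.*

*(ii) A diffusion on $\mathbb R^N$, $N\ge3$, satisfies Aronson's two-sided Gaussian bounds for all $t>0$ if and only if $\int_0^\infty P_t(x,dy)\,dt\asymp|x-y|^{2-N}dy$.*

Part (ii) applies to Brownian motion with any drift, however singular, for which the process exists.

Volume doubling and the parabolic Harnack inequality both fail for BMVD [CL]. Nevertheless, Green functions control the heat kernel on $E$ as well.

**Theorem 1.5.** *Let $X$ be any diffusion on $E$. Suppose that there are $r_0\in(0,1]$ and $\kappa\in(0,\frac14]$ with the following properties.*

*(G1) For all balls $B=B(x,r)$ of $(D_k,d)$ with $k\in\{1,2\}$ and $r\le r_0$, and all $z\in\kappa B$,*
$$G_B(z,dy)\asymp\Big(\int_{d(z,y)^2}^{r^2}q_0^\circ(s,z,y)\,ds\Big)m_p(dy)\quad\text{on }\kappa B.$$

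*(G2) For $O=\{\delta<r_0\}$, we have $G_O(a^*,\cdot)\le Cm_p$ on $O$ and $G_O(a^*,\cdot)\ge c\,m_p$ on $\{\delta<\kappa r_0\}$.*

*Then $X$ has a transition density satisfying (1.1) for every $T>0$.*

Condition (G1) is the usual Green function estimate for Brownian motion near a smooth boundary. Condition (G2) is the case $x=a^*$ of the Green function estimate in [L]. Thus Theorem 1.5 reverses the direction of the argument in [L], and it needs no formula for the drift. We do not treat large times on $E$.

We write $f\asymp g$ if $cg\le f\le Cg$. The constants $c,C$ depend only on the constants in the hypotheses, and may change from line to line. Bounds on densities hold almost everywhere in the last variable. We put $\bar B(x,r)=\{y:d(x,y)\le r\}$.

Section 2 shows that (EHI) and (E) force the process to follow any given curve with positive probability. Section 3 contains the substitute for the spectral theorem: the exit time from a ball is still random when the exit point is known, and this makes the semigroup analytic. Section 4 constructs the invariant measure and proves Theorem 1.3. Section 5 proves Theorem 1.5.

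## 2 Preliminaries: Exit Times and Hitting Probabilities

We assume (EHI) and (E) in this section. The first lemma is the classical argument of Barlow and Bass [BB].

**Lemma 2.1.** *For $B=B(x,r)$ we have $\sup_z\mathbb E_z\tau_B\le Cr^\beta$ and*
$$\mathbb P_x(\tau_B\le t)\le C\exp\big(-c(r^\beta/t)^{1/(\beta-1)}\big).$$

*Proof.* The first bound holds because $B\subset B(z,2r)$ for $z\in B$. It gives
$$cr^\beta\le\mathbb E_x\tau_B\le t+Cr^\beta\,\mathbb P_x(\tau_B>t).$$
Hence $\mathbb E_x\exp(-\tau_B/(\theta r^\beta))\le e^{-\gamma}$ for some constants $\theta,\gamma>0$. To leave $B$, the path must leave $n$ successive balls of radius $r/n$, so
$$\mathbb P_x(\tau_B\le t)\le\exp\big(tn^\beta/(\theta r^\beta)-\gamma n\big).$$
Take $n$ to be the integer part of a small multiple of $(r^\beta/t)^{1/(\beta-1)}$. ∎

For reversible walks, hitting estimates of the next kind follow from (EHI) and the symmetry of the Green function [Ba]. We show instead that their failure would force ballistic motion.

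**Lemma 2.2.** *If $d(x,y)\le2r$, then $\mathbb P_x(\sigma_{\bar B(y,r)}<\tau_{B(y,4r)})\ge c$.*

*Proof.* Denote this probability by $\eta$. We may assume $d(x,y)>r$. Let $n\ge20$ and $s=r/n$. Choose a curve $\gamma:[0,\ell]\to M$ from $y$ to $x$, parametrized by arc length, with $\ell\le d(x,y)+s$. Then
$$a-s\le d(y,\gamma(a))\le a.$$
Let $W$ be the open $s$-neighborhood of $\gamma$. For $0\le j<n$, let $W_j$ be the open $8s$-neighborhood of $\gamma([js,\ell])$.

If $V$ is any of these sets, then $h_V(z)=\mathbb P_z(X_{\tau_V}\in B(y,r))$ is harmonic in $V$ and $h_V(x)\le\eta$. Applying (EHI) along $\gamma$ gives a constant $C_n$ with
$$h_W(y)\le C_n\eta,\qquad h_{W_j}\le C_n\eta\ \text{ on }B(\gamma(js),4s).\tag{2.1}$$

Now start the process at $y$. Put $R_t=d(y,X_t)$ and $\tau=\tau_{B(y,r)}$. Outside an event of probability $C_n\eta$, the path stays in $W$ before $\tau$. It then satisfies $d(X_t,\gamma(R_t))\le3s$, and so
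$$d(X_t,X_{t'})\le|R_t-R_{t'}|+6s,\qquad t,t'<\tau.\tag{2.2}$$
Apply (2.1) at the first time $R=js$. Outside a further event of probability $C_n\eta$, the path stays in $W_j$ from then until $\tau$, and hence $R\ge(j-9)s$ during this period. Therefore, with probability at least $1-(n+1)C_n\eta$, (2.2) holds and $R$ never falls more than $10s$ below its running maximum before $\tau$.

Let $T_0=0$, and let $T_{i+1}$ be the first exit time from $B(X_{T_i},17s)$ after $T_i$. On the event just described, each step completed before $\tau$ changes $R$ by at least $11s$, and this change must be an increase. So $\tau\le T_n$ on that event.

By (E), $\mathbb E_yT_n\le Cn^{1-\beta}r^\beta$. With $t=n^{(1-\beta)/2}r^\beta$ we obtain
$$1\le(n+1)C_n\eta+\mathbb P_y(T_n>t)+\mathbb P_y(\tau\le t).$$
The last two terms tend to zero uniformly as $n\to\infty$, by Markov's inequality and Lemma 2.1. Fixing a large $n$ gives $\eta\ge c$. ∎

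**Lemma 2.3.** *For each $\eta\in(0,1)$ there is $c_\eta>0$ with the following property. Let $\gamma$ be a curve from $x$ to $y$ of length at most $r/\eta$. With $\mathbb P_x$-probability at least $c_\eta$, the path stays within distance $\eta r$ of $\gamma$ until time $r^\beta/\eta$, and lies in $B(y,\eta r)$ throughout $[\eta r^\beta,r^\beta/\eta]$.*

*Proof.* By Lemmas 2.1 and 2.2, from any point of $\bar B(w,2s)$ the process has probability at least $c$ of reaching $\bar B(w,s)$ within time $Cs^\beta$ and without leaving $B(w,4s)$. Apply this at $n$ equally spaced points of $\gamma$, with $s=r/(\eta n)$. Since $\beta>1$, we can fix $n$ so that $Cns^\beta\le\eta r^\beta$ and $4s<\eta r$.

It remains to keep the process in $B(y,4s)$. From $\bar B(y,s)$, leaving $B(y,2s)$ takes time at least $cs^\beta$ with probability at least $1/2$. The process then returns to $\bar B(y,s)$ before leaving $B(y,4s)$ with probability at least $c$. A number of such cycles depending only on $\eta$ lasts longer than $r^\beta/\eta$. ∎

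## 3 Time Derivative Estimates and the Parabolic Harnack Inequality

We keep (EHI) and (E) until Proposition 3.4. All hypotheses are invariant under rescaling of distance and time, so we may take $r=1$ in proofs.

**Lemma 3.1.** *There are $\theta,\eta>0$ with the following property. If $\tau=\tau_{B(x,r)}$, $\operatorname{Re}\lambda\ge0$, $|\operatorname{Im}\lambda|=\theta r^{-\beta}$, and $f$ is a complex Borel function with $|f|\le1$, then*
$$\big|\mathbb E_x\big[e^{-\lambda\tau}f(X_\tau)\big]\big|\le1-\eta.$$

*Proof.* Take $r=1$, and let $\mathbb E_x\tau\le C_0$. Let $\omega$ be the law of $X_\tau$, and let $\pi_w$ be the conditional law of $\tau$ given $X_\tau=w$.

By Lemma 2.3, the process stays in $B(x,\frac12)$ until time $8C_0$ with probability at least $c$. The Markov property at that time and (EHI) give, for some $c_1\in(0,\frac14)$,
$$\mathbb P_x(\tau>8C_0,\ X_\tau\in A)\ge c_1\,\omega(A)\qquad\text{for all Borel }A.$$
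Thus $\pi_w((8C_0,\infty))\ge c_1$ for $\omega$-almost every $w$.

On a set of $\omega$-measure at least $1/2$, the mean of $\pi_w$ is at most $2C_0$. Put $L=4C_0/c_1$. For almost every $w$ in this set,
$$\pi_w([0,4C_0])\ge\tfrac12,\qquad\pi_w((8C_0,L])\ge\tfrac12c_1.$$
Take $\theta=1/L$. For $t$ and $t'$ in these two intervals we have $c_1\le\theta|t-t'|\le1$. Therefore
$$\Big|\int e^{-\lambda t}\pi_w(dt)\Big|^2=\iint e^{-(t+t')\operatorname{Re}\lambda}\cos(\theta(t-t'))\,\pi_w(dt)\pi_w(dt')\le1-\frac{c_1}4(1-\cos c_1).$$
For all other $w$ the left side is at most $1$. Integrating against $\omega$ proves the lemma. ∎

**Proposition 3.2.** *For every ball $D$, every bounded Borel $f$, and $0<s<t$,*
$$\|P^D_tf-P^D_sf\|_\infty\le C\,\frac{t-s}s\,\|f\|_\infty.$$

*Proof.* For $\operatorname{Re}\lambda>0$ let $R_\lambda=\int_0^\infty e^{-\lambda t}P_t^D\,dt$, acting on bounded complex Borel functions. We claim that
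$$\|R_\lambda\|\le C/|\lambda|.\tag{3.1}$$
Since $\|R_\lambda\|\le1/\operatorname{Re}\lambda$, it suffices to prove the bound $Cr^\beta$, where $r^\beta=\theta/|\operatorname{Im}\lambda|$. If $r$ exceeds the radius of $D$, this follows from Lemma 2.1. Otherwise, for $x\in D$ and $\tau=\tau_{B(x,r)}$,
$$R_\lambda f(x)=\mathbb E_x\int_0^{\tau\wedge\tau_D}e^{-\lambda t}f(X_t)\,dt+\mathbb E_x\big[e^{-\lambda\tau}R_\lambda f(X_\tau);\ \tau<\tau_D\big].$$
Let $q=\mathbb P_x(\tau\ge\tau_D)$. By Lemma 3.1, the last term has modulus at most
$$\min(1-q,\ 1-\eta+q)\,\|R_\lambda f\|_\infty\le(1-\eta/2)\,\|R_\lambda f\|_\infty.$$
The first term has modulus at most $Cr^\beta\|f\|_\infty$. Absorbing the last term proves (3.1).

By the resolvent identity and a Neumann series, $R_\lambda$ extends holomorphically to a sector $|\arg\lambda|<\pi/2+c$, with the bound (3.1). The inverse Laplace integral along a contour in this sector defines a function $F(t)$ whose Laplace transform is $R_\lambda f$ and which satisfies $\|F'(t)\|_\infty\le C\|f\|_\infty/t$; see [ABHN, Section 2.6].

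If $f$ is continuous, then $t\mapsto P_t^Df(x)$ is right-continuous, so it equals $F(t)(x)$. This bounds the total variation of $P^D_t(x,\cdot)-P_s^D(x,\cdot)$, and the assertion follows for all Borel $f$. ∎

With a time derivative bound in hand, parabolic regularity reduces to elliptic regularity, as in [HS, GT1].

**Lemma 3.3.** *For each $\eta>0$ there is $a\in(0,1)$ with the following property. If $0\le u\le1$ is caloric in $(t-r^\beta,t]\times B(x,r)$, then $|u(t,z)-u(t,x)|\le\eta$ for $z\in B(x,ar)$.*

*Proof.* Take $r=1$ and $D=B(x,\frac12)$. For small $b>0$ put $v(s,\cdot)=P^D_s\,u(t-b,\cdot)$. For $z\in B(x,\frac14)$, Lemma 2.1 gives
$$|u(t,z)-v(b,z)|\le\mathbb P_z(\tau_D\le b)\le Ce^{-cb^{-1/(\beta-1)}}.$$

Let $\varrho<\frac14$, $\tau=\tau_{B(x,\varrho)}$ and $\tau'=\tau\wedge(b/2)$. For $z\in B(x,\varrho)$ we have $v(b,z)=\mathbb E_zv(b-\tau',X_{\tau'})$. Proposition 3.2 and Markov's inequality therefore give
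$$|v(b,z)-\mathbb E_zv(b,X_\tau)|\le C\,\mathbb E_z\tau/b\le C\varrho^\beta/b.$$

The function $z\mapsto\mathbb E_zv(b,X_\tau)$ is harmonic in $B(x,\varrho)$ and takes values in $[0,1]$. Iterating (EHI) shows that its oscillation on $B(x,a)$ is at most $C(a/\varrho)^c$. Choose first $b$, then $\varrho$, and then $a$. ∎

We will also use the following chained form of (PHI).

> **(PHI′)** Let $\gamma$ be a curve from $x$ to $y$ of length at most $r/\eta$, and let $\eta r^\beta\le t-s\le r^\beta/\eta$. If $u$ is caloric in the product of $(s-\eta r^\beta,t]$ and the $\eta r$-neighborhood of $\gamma$, then $u(s,x)\le C_\eta u(t,y)$.

To deduce it from (PHI), divide $\gamma$ and $[s,t]$ into $n$ equal parts, and use balls of radius $((t-s)/(2n))^{1/\beta}$. For large $n$ this radius is less than $\eta r$. Since $\beta>1$, it also exceeds twice the length of each part of $\gamma$.

**Proposition 3.4.** *Conditions (a) and (b) of Theorem 1.3 are equivalent.*

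*Proof.* Assume (a). We use a form of the growth argument of Krylov and Safonov [KrS]. Take $r=1$ and let $u$ be caloric in $(0,4]\times B(x,1)$. The bounded caloric functions
$$\mathbb E_z\big[(u\wedge n)(t-\tau,X_\tau)\big],\qquad\tau=(t-\tfrac14)\wedge\tau_{B(x,15/16)},$$
increase to $u$ on $(\frac14,4]\times B(x,\frac{15}{16})$. We work only in this cylinder, so we may assume that $u$ is bounded.

There is $\gamma>0$ such that, for $z_*\in B(x,\frac12)$, $z\in B(x,\frac34)$, $s\in[1,4]$ and $\varrho\le1$,
$$\mathbb P_{z_*}\big(X_s\in B(z,\varrho),\ s<\tau_{B(x,7/8)}\big)\ge c\varrho^\gamma.\tag{3.2}$$
Indeed, put $\varrho_j=2^{-j-4}$, and let $J\ge0$ be minimal with $\varrho_J\le\varrho$. Use Lemma 2.3 once to be in $B(z,\varrho_0)$ at time $s-\sum_{j=1}^J\varrho_j^\beta$. Then use it for $j=1,\dots,J$ to move from $B(z,\varrho_{j-1})$ into $B(z,\varrho_j)$ in time $\varrho_j^\beta$. Each stage can be performed inside $B(x,\frac78)$ with probability at least $c$, which proves (3.2).

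On $Q=(\frac12,2]\times B(x,\frac34)$ define
$$\varrho(t,z)=\min\big\{(t-\tfrac12)^{1/\beta},\ \tfrac34-d(x,z)\big\},\qquad\Lambda=\sup_Q\varrho^\gamma u.$$
Choose $(t,z)\in Q$ with $\varrho^\gamma u(t,z)\ge\Lambda/2$, where now $\varrho=\varrho(t,z)$. On $(t-(\varrho/2)^\beta,t]\times B(z,\varrho/2)$ the weight is at least $\varrho/2$, so $u\le2^{\gamma+1}u(t,z)$ there. By Lemma 3.3, $u(t,\cdot)\ge u(t,z)/2$ on $B(z,c\varrho)$.

For $(t_*,z_*)\in[3,4]\times B(x,\frac12)$, (3.2) now gives
$$u(t_*,z_*)\ge c\varrho^\gamma u(t,z)\ge c\Lambda.$$
The weight is at least $1/4$ on $[1,2]\times B(x,\frac12)$, so (PHI) follows.

Conversely, assume (PHI). Then (EHI) is immediate. Let $B=B(x,r)$. The function $\mathbb P_z(\tau_B>t)$, extended by $1$ for $t\le0$, is caloric in $\mathbb R\times B$. Hence $\mathbb P_x(\tau_B>r^\beta)\ge c$, which gives the lower bound in (E).

Choose $w$ with $d(x,w)=2r$. By what we just proved, $P_{r^\beta}(w,B(w,r))\ge c$. By (PHI′), $P_{2r^\beta}(z,B(w,r))\ge c$ for every $z\in B$. So $\inf_{z\in B}\mathbb P_z(\tau_B\le2r^\beta)\ge c$, and the upper bound in (E) follows. ∎

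## 4 Heat Kernel and Green Function Estimates

For an open set $D\supset B(x,4r)$ and a Borel set $A\subset B(x,r)$, define
$$S_D(A)=\sup\{P^D_t(z,A):\ t\ge r^\beta\ \text{ or }\ z\notin B(x,2r)\}.$$

**Lemma 4.1.** *Assume (PHI). Then*
$$P^D_{r^\beta}(z,A)\le S_D(A)\,\mathbb P_z(\sigma_{\bar B(x,2r)}\le r^\beta),\qquad z\in D,\tag{4.1}$$
$$P^D_t(z,A)\ge cS_D(A),\qquad z\in B(x,3r),\quad 2r^\beta\le t\le3r^\beta.\tag{4.2}$$
*Suppose also that $\mu$ is doubling and that, for all $x$, $r$ and $A\subset B(x,r)$,*
$$S_M(A)\asymp\mu(A)/V(x,r).\tag{4.3}$$
*Then (HK) holds for $\mu$.*

*Proof.* Inequality (4.1) is the strong Markov property at $\sigma_{\bar B(x,2r)}$.

Let $u(t,z)=P_t^D(z,A)$. The Markov property also shows that $S_D(A)$ is the supremum of $u$ over
$$\big(\{r^\beta\}\times\bar B(x,2r)\big)\cup\big([0,r^\beta]\times\{d(x,\cdot)=2r\}\big).$$
The function $u$ is caloric in $(0,\infty)\times B(x,4r)$. When extended by zero to $t\le0$, it is also caloric in $\mathbb R\times(B(x,4r)\setminus\bar B(x,r))$. By (PHI′), each value on the displayed set is at most $Cu(\frac32r^\beta,w)$ for some $w\in\bar B(x,2r)$. One more application of (PHI′) gives (4.2).

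Now assume (4.3). The upper bound in (HK) follows from (4.1), Lemma 2.1 and doubling. By (4.2),
$$P_t(z,dy)\ge c\,\mu(dy)/V(z,t^{1/\beta})\qquad\text{for }d(z,y)<(t/2)^{1/\beta}.$$
The usual chain argument, with $n\asymp1+(d(x,y)^\beta/t)^{1/(\beta-1)}$ steps along a nearly shortest curve, gives the lower bound. ∎

**Proposition 4.2.** *Under (PHI) there is a nonzero invariant measure $m$ that is finite on balls. It is unique up to a constant factor, is doubling, and satisfies (4.3).*

*Proof.* Let $\nu$ be finite on balls and satisfy $\frac12\nu\le\nu P_t\le2\nu$ for $t\le2r^\beta$. Write $B=B(x,r)$. By Lemma 2.3,
$$\mathbb P_z(\sigma_{\bar B(x,2r)}\le r^\beta)\le CP_{2r^\beta}(z,B).$$
Integrating this inequality, (4.1) and (4.2) against $\nu$ gives
$$\nu(2B)\le C\nu(B),\qquad\nu(A)\asymp S_M(A)\,\nu(B)\quad\text{for }A\subset B.\tag{4.4}$$
So every nonzero invariant measure that is finite on balls is doubling and satisfies (4.3).

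By (4.4), any two such measures $m,m'$ are comparable on all of $M$. Let $a$ be the largest number with $m'\ge am$. Then $m'-am$ is invariant and dominates no positive multiple of $m$, so it vanishes. This proves uniqueness.

For existence, fix $x_0$ and put
$$\nu_n=\int_n^\infty e^{-s/n}P_s(x_0,\cdot)\,ds.$$
Clearly $\nu_nP_t\le e^{t/n}\nu_n$. For $t\le n$, (PHI) gives
$$\nu_n-\nu_nP_t\le\int_n^{n+t}P_s(x_0,\cdot)\,ds\le C(t/n)\nu_n.$$
Thus
$$|\nu_nP_t-\nu_n|\le C(t/n)\nu_n,\tag{4.5}$$
and (4.4) applies to $\nu_n$ for $r\le cn^{1/\beta}$. Also $\nu_n(M)\le n\le C\nu_n(B(x_0,cn^{1/\beta}))$ by Lemma 2.3. It follows that the measures $m_n=\nu_n/\nu_n(B(x_0,1))$ satisfy, for all large $n$,
$$m_n(B(x_0,R))\le CR^C,\qquad R\ge1.\tag{4.6}$$

By (4.2) and (4.4), on each ball $B(x_0,r)$ the measures $m_n$ have uniformly bounded densities with respect to $P_{2r^\beta}(x_0,\cdot)$ for large $n$. Weak compactness and a diagonal argument give a subsequence converging to a measure $m$ on all bounded Borel sets. We have $m(B(x_0,1))=1$.

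For bounded $A$, Lemma 2.1 shows that $P_t(z,A)$ decays faster than any power of $d(x_0,z)$. Together with (4.6), this gives $m_nP_t(A)\to mP_t(A)$. By (4.5), $m$ is invariant. ∎

**Proposition 4.3.** *If (G) holds for a doubling measure $\mu$, then (EHI) and (E) hold. Moreover, there is $K$ such that*
$$S_D(A)\asymp\mu(A)/V(x,r)\qquad\text{for }A\subset B(x,r)\text{ and all open }D\supset B(x,Kr).\tag{4.7}$$

*Proof.* For $B=B(x,r)$ we have
$$G_B(x,\kappa B)\le\mathbb E_x\tau_B\le G_{\kappa^{-1}B}(x,B).$$
Integrating (G) gives (E).

For (EHI) we use a balayage argument, as in [GT1]. Let $h$ be bounded and harmonic in $2B$. Put $\Sigma=\{\kappa r/2<d(x,\cdot)<\kappa r\}$ and
$$v_n(z)=\mathbb E_z\Big[h(X_{\tau_B})\exp\Big(-n\int_0^{\tau_B}\mathbf 1_\Sigma(X_s)\,ds\Big)\Big].$$
The Markov property gives $h-v_n=G_B(n\mathbf 1_\Sigma v_n)$. By (G), the values of the right side at any two points of $\frac\kappa4B$ are comparable. A continuous path from $\frac\kappa4B$ spends positive time in $\Sigma$ before leaving $B$, so $v_n\to0$ on $\frac\kappa4B$. This gives the Harnack inequality on $\frac\kappa4B$, and (EHI) follows by chaining. By Proposition 3.4, (PHI) holds.

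Let $D'=B(x,Kr)$ with $K\ge4/\kappa$, and choose $z$ with $d(x,z)=2r$. By (4.2) and the definition of $S_{D'}$,
$$cr^\beta S_{D'}(A)\le G_{D'}(z,A)\le(r^\beta+\mathbb E_z\tau_{D'})\,S_{D'}(A).$$
So (G) gives (4.7) for $D'$, with constants depending on $K$. For $D\supset D'$ we have $S_D\ge S_{D'}$ and
$$cS_D(A)\le P^D_{2r^\beta}(x,A)\le S_{D'}(A)+\mathbb P_x(\tau_{D'}\le2r^\beta)\,S_D(A).$$
Here $c$ is independent of $K$. For large $K$, Lemma 2.1 lets us absorb the last term. ∎

**Proof of Theorem 1.3.** Proposition 3.4 gives (a)⇔(b). Proposition 4.2 and Lemma 4.1 give (b)⇒(c) and the assertions about $m$. Proposition 4.3 and Lemma 4.1 show that (G) implies both (a) and (HK) for the same measure. It remains to derive (G) from (HK).

Since $M$ is connected and unbounded, $\mu$ is reverse doubling: $V(x,Kr)\ge cK^cV(x,r)$ for $K\ge1$. Let $B=B(x,r)$. For large $K$, (HK) gives $\sup_{z\in B}P_{Kr^\beta}(z,B)\le1/2$, so $\mathbb E_z\tau_B\le Cr^\beta$. Hence, for $z\in B$ and $A\subset B$,
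$$G_B(z,A)\le\int_0^{r^\beta}P_t(z,A)\,dt+Cr^\beta\mu(A)/V(x,r).$$
Integrating the upper bound in (HK) gives the upper bound in (G).

Let $z,y\in\kappa B$ and $d(z,y)^\beta\le t\le(4\kappa r)^\beta$. The strong Markov property at $\tau_B$ gives
$$P_t^B(z,dy)\ge\Big(\frac c{V(z,t^{1/\beta})}-\frac C{V(x,r)}\Big)\mu(dy).$$
For small $\kappa$, reverse doubling makes the second term at most half the first. Integrating over this range of $t$ gives the lower bound in (G). ∎

**Proof of Corollary 1.4.** A time change as in (i) preserves bounded harmonic functions and changes exit times by bounded factors. So it preserves (a).

For (ii), let $G=\int_0^\infty P_t\,dt$. Gaussian bounds give the stated estimate for $G$ by integration. Conversely, that estimate and the identity
$$G_B(z,\cdot)=G(z,\cdot)-\mathbb E_z[G(X_{\tau_B},\cdot);\tau_B<\infty]$$
give (G) for Lebesgue measure, with $\beta=2$ and small $\kappa$. Theorem 1.3 then gives (HK). ∎

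**Remark 4.4.** The proofs of (E), (PHI), Lemma 2.1, (4.1), (4.2) and (4.7) from (G) are local. For a given ball $B(x,r)$, they use (G) only on balls inside $B(x,Kr)$, where $K$ depends only on the constants. This is why Proposition 3.2 was stated for killed semigroups.

## 5 Small Time Heat Kernel Estimates on Spaces with Varying Dimension

Assume the hypotheses of Theorem 1.5. Let $\sigma=\inf\{t>0:X_t=a^*\}$, and let $P^\circ_t$ be the transition function killed at $\sigma$. Balls are taken in $(D_k,d)$. The constant $t_0>0$ is small and will be decreased finitely many times.

**Lemma 5.1.** *For $t\le t_0$, the kernel $P_t^\circ$ has a density $p^\circ$ with $cq^\circ_C\le p^\circ\le Cq^\circ_c$. Moreover,*
$$\mathbb P_x(\sigma\le t)\le Ce^{-c\delta(x)^2/t},\qquad\mathbb P_x(\sigma>t)\le C\delta(x)/\sqrt t\qquad(x\ne a^*).\tag{5.1}$$

*Proof.* Put $\phi=1\wedge\delta$ and $\mu=\phi^2m_p$ on $D_k$. This measure is doubling, and for $d(z,y)\le s\le1$,
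$$V(z,s)\asymp s^k(\phi(z)+s)^2,\qquad q_0^\circ(s^2,z,y)\asymp\phi(z)\phi(y)/V(z,s).\tag{5.2}$$

Fix $x\in D_k$. Let $B_0=B(x,r_0)$ and $B_1=\frac\kappa4B_0$, and put
$$h=G_{B_0}(\cdot,\kappa B_0\setminus\tfrac\kappa2B_0),\qquad h(a^*)=0.$$
By (G1), $h\asymp\phi$ on $\bar B(x,\kappa r_0/4)$. The process $h(X_{t\wedge\tau_{B_1}})$ is a bounded martingale. The corresponding Doob transform $X^h$, stopped on leaving $B_1$, never reaches $a^*$ and is a diffusion on $D_k$.

For balls $B\subset B_1$, its Green measure is $G_B(z,dy)h(y)/h(z)$. By (G1) and (5.2), it satisfies (G) in these balls, for $\mu$ and $\beta=2$. So there is $r_1>0$, independent of $x$, such that Remark 4.4 applies to all balls of radius at most $4r_1$ centered in $B(x,4r_1)$, and $B(x,8r_1)\subset B_1$.

We first bound exit probabilities. Let $B=B(x,r)$ with $r\le r_1$, and put $v(t,z)=\mathbb P_z(\tau_B\le t,\ \tau_B<\sigma)$, with $v=0$ for $t\le0$. Then $v/h$ is caloric for $X^h$ in $\mathbb R\times B$. The ball $\frac12B$ contains a point where $h\ge c(\phi(x)+r)$. Hence (PHI) gives $v/h\le C/(\phi(x)+r)$ on $\mathbb R\times\frac12B$. Stopping $X^h$ on leaving $\frac14B$ and using Lemma 2.1, we obtain
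$$\mathbb P_x(\tau_{B(x,r)}\le t,\ \tau_{B(x,r)}<\sigma)\le C\frac{\phi(x)}{\phi(x)+(r\wedge1)}\,e^{-cr^2/t}.\tag{5.3}$$
For $t\le t_0$ this extends to all $r>0$, by iterating over steps of length $r_1$ as in Lemma 2.1.

Next apply (4.1), (4.2) and (4.7) to $X^h$, with $D=B_1$. Together with Lemma 2.1 and (5.2), they give
$$P_t^{B_1}(z,dy)\le Cq_c^\circ(t,z,y)\,m_p(dy),\qquad z\in B_1,\ y\in B(x,r_1),\tag{5.4}$$
$$P_t^\circ(x,dy)\ge\frac{c\,\phi(x)\phi(y)}{V(x,\sqrt t)}\,m_p(dy),\qquad d(x,y)<\sqrt{t/2}.$$
The second bound holds for every $x$. Chaining it with respect to $\mu$ proves $p^\circ\ge cq_C^\circ$.

For the upper bound, take $A\subset B(x,r_1)$ and put
$$S=\sup\{P_s^\circ(w,A):s\le t,\ w\notin B(x,2r_1)\}.$$
It suffices to consider $w$ with $d(x,w)=2r_1$. The strong Markov property at $\tau_{B_1}$, (5.3) and (5.4) give, for $t\le t_0$,
$$S\le Ce^{-c/t}\int_A\phi\,dm_p+\tfrac12S.$$
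For $z\in B(x,3r_1)$, stop the process on leaving $B_1$. For all other $z$, stop it on entering $\bar B(x,2r_1)$. In both cases (5.3) gives
$$P_t^\circ(z,A)\le P_t^{B_1}(z,A)+C\phi(z)e^{-c(1+d(z,x)^2)/t}\int_A\phi\,dm_p.$$
With (5.4), this proves $p^\circ\le Cq_c^\circ$.

The first bound in (5.1) follows from (5.3) with $r=\delta(x)/2$. The second follows by integrating $p^\circ$. ∎

By (5.1) and continuity of paths, $a^*$ is regular for itself. By (G2), the process spends zero time at $a^*$. We may therefore use Itô's excursion theory; see [Bl]. Let $L$ be the local time at $a^*$, let $\mathbf n$ be the excursion measure, and let $\zeta$ be the length of an excursion. Under $\mathbf n$ the process is strong Markov with transition function $P_t^\circ$. Put
$$\mathbf n_t=\mathbf n(X_t\in\cdot,\ t<\zeta),\qquad N_t=\int_0^t\mathbf n_s\,ds,\qquad U(ds)=\mathbb E_{a^*}\,dL_s.$$
The compensation formula gives
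$$P_t(a^*,A)=\int_0^t\mathbf n_{t-s}(A)\,U(ds),\qquad a^*\notin A.\tag{5.5}$$
It also gives $G_O(a^*,\cdot)=\mathbb E_{a^*}[L_{\tau_O}]\,\nu$, where
$$\nu=\int_0^\infty\mathbf n(X_s\in\cdot,\ s<\zeta\wedge\tau_O)\,ds.$$
By (G2) we can normalize $L$ so that $\mathbb E_{a^*}L_{\tau_O}=1$. Then $\nu=G_O(a^*,\cdot)$ and $\mathbf n(\tau_O<\zeta)\le1$.

**Lemma 5.2.** *There is $\eta>0$ such that, for $t\le t_0$,*
$$\mathbf n_t(dy)\le C\delta(y)t^{-3/2}e^{-c\delta(y)^2/t}\,m_p(dy),\qquad N_t\ge c\,m_p\ \text{ on }\{\delta\le\eta\sqrt t\}.\tag{5.6}$$
*On $(0,t_0]$ we also have*
$$\mathbf n(\zeta\in dt)\le Ct^{-3/2}dt,\qquad\mathbb P_x(\sigma\in dt)\le Ct^{-1}e^{-c\delta(x)^2/t}dt\quad(x\ne a^*).\tag{5.7}$$

*Proof.* Let $r=\sqrt t$, and let $T_r$ be the first time that $\delta(X)=r$. Cover $\{\delta=r\}\cap D_k$ by balls $B(w_j,r/2)$ whose centers lie in this set and are $r/2$-separated. By (G1), an excursion with $X_{T_r}\in B(w_j,r/2)$ spends on average at least $cr^2$ further time in $B(w_j,r)$ before leaving it. So (G2) gives
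$$\mathbf n\big(X_{T_r}\in B(w_j,r/2)\big)\le Cr^{-2}\nu(B(w_j,r))\le Cr^{k-2}.$$
For $y\in D_k$ with $\delta(y)\ge2r$, the strong Markov property at $T_r$ and Lemma 5.1 bound the density of $\mathbf n_t$ at $y$ by
$$Cr^{-2}\sum_je^{-cd(w_j,y)^2/t}\le Ct^{-1}e^{-c\delta(y)^2/t}.$$

In particular, $N_t\le Cm_p$ on $\{\delta\ge r_0/2\}$. The same bound holds on $\{\delta<r_0/2\}$. There the part of an excursion before $\tau_O$ contributes at most $\nu$, and the part after $\tau_O$ is controlled by Lemma 5.1 and $\mathbf n(\tau_O<\zeta)\le1$. Now
$$\mathbf n_t=\frac2t\int_0^{t/2}\mathbf n_sP^\circ_{t-s}\,ds\le C\delta\,t^{-3/2}m_p,$$
which completes the upper bound in (5.6).

For the lower bound, observe that
$$\nu\le N_t+\nu P_t^\circ\le N_t+C(\delta/\sqrt t)\,m_p,$$
and use (G2).

Finally, let $I=[t,t+b]$ with $b\le t$. For every $s\in[t/2,t)$,
$$\mathbb P_x(\sigma\in I)=\int P_s^\circ(x,dz)\,\mathbb P_z(\sigma+s\in I).$$
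Average over $s$, and use $\int\mathbb P_z(\sigma+s\in I)\,ds\le b\,\mathbb P_z(\sigma\le2t)$ together with Lemma 5.1. This gives the second bound in (5.7). The same computation, with $\mathbf n_s$ in place of $P_s^\circ(x,\cdot)$ and with (5.6), gives the first. ∎

**Lemma 5.3.** *For $t\le t_0$ we have $U([0,t])\asymp\sqrt t$. Moreover, $U(dt)\le Ct^{-1/2}dt$ on $[0,t_0]$.*

*Proof.* By (5.6), $H(t):=\mathbf n(\zeta\wedge t)=N_t(E)\asymp\sqrt t$. Since no time is spent at $a^*$, we have $\int_0^tH(t-s)\,U(ds)=t$. Hence
$$t\le U([0,t])H(t)\le2t,$$
which proves the first assertion.

The Laplace transform of $U$ is $1/\mathbf n(1-e^{-\lambda\zeta})$. Differentiating it gives
$$t\,U(dt)=(U*U*\pi)(dt),\qquad\pi(ds):=s\,\mathbf n(\zeta\in ds)\le Cs^{-1/2}ds\ \text{ on }(0,t_0].\tag{5.8}$$
Fix $b>0$ and put
$$\Lambda=\sup_{b\le t\le t_0/2}\sqrt t\,U([t,t+b])/b<\infty.$$
Values $t\le8b$ contribute at most $C$ to this supremum. For $t>8b$, evaluate (5.8) on $[t,t+b]$. Fix $a\le1/4$, and split according to the variable $s$ of $\pi$.

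- The part with $s\ge at$ is at most $C(at)^{-1/2}\,b\,U([0,2t])^2\le Ca^{-1/2}b\sqrt t$.
- If $s<at$, one of the two variables of $U$ is at least $3t/8$. Integrating that variable first bounds this part by $C\pi([0,at])\,U([0,2t])\,\Lambda b/\sqrt t\le C\sqrt a\,\Lambda b\sqrt t$.

Thus $\Lambda\le Ca^{-1/2}+C\sqrt a\,\Lambda$. Choosing $a$ small bounds $\Lambda$ independently of $b$, which proves the second assertion. ∎

**Proof of Theorem 1.5.** We first take $t\le t_0$.

*Upper bound.* The process is at $a^*$ with probability zero at almost every time. Since $\sigma$ has a density by (5.7), the Markov property extends this to every $t\in(0,t_0]$. By (5.5), (5.6) and Lemma 5.3, the measure $P_t(a^*,\cdot)$ has a density at most
$$C\int_0^t(t-s)^{-1/2}\,\delta(y)s^{-3/2}e^{-c\delta(y)^2/s}\,ds\le Ct^{-1/2}e^{-c\delta(y)^2/t}.$$
For $x\ne a^*$ we have
$$P_t(x,\cdot)=P_t^\circ(x,\cdot)+\mathbb E_x[P_{t-\sigma}(a^*,\cdot);\sigma\le t].$$
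Split the expectation at $\sigma=t/2$, using (5.1) before this time and (5.7) after it. Its density is then at most $Ct^{-1/2}e^{-c(\delta(x)^2+\delta(y)^2)/t}$. With Lemma 5.1, this gives $p\le Cq_c$.

*Lower bound.* Let $F=\{\delta\le\eta\sqrt t\}$, with $\eta$ small. By (5.1), $\mathbb P_x(\sigma\le t/2)\ge1/2$ for $x\in F$. So (5.5), (5.6) and Lemma 5.3 give
$$\int_0^tP_s(x,\cdot)\,ds\ge\tfrac12U([0,t/4])\,N_{t/4}\ge c\sqrt t\,m_p\quad\text{on }F,\qquad x\in F.\tag{5.9}$$
Let $J=[\eta\sqrt t/2,\eta\sqrt t]\subset D_1$. By Lemma 5.1, $p^\circ(s,z,w)\ge ct^{-1/2}$ for $z,w\in J$ and $s\in[2t,6t]$. For $t'\in[4t,6t]$, write
$$P_{t'}=t^{-2}\int_0^t\!\!\int_0^tP_s\,P_{t'-s-s'}\,P_{s'}\,ds\,ds',$$
and restrict both intermediate points to $J$. Applying (5.9) twice gives
$$p(t',x,y)\ge ct^{-2}\cdot\sqrt t\,m_p(J)\cdot t^{-1/2}m_p(J)\cdot\sqrt t\ge ct^{-1/2},\qquad x,y\in F.$$
If $x\notin F$, first move into $F$ in time $t$ using $p^\circ$. By Lemma 5.1 this costs a factor $ce^{-C\delta(x)^2/t}$. If $y\notin F$, add a final step of the same kind. Thus, for all $x$ and $y$,
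$$p(6t,x,y)\ge ct^{-1/2}e^{-C(\delta(x)+\delta(y))^2/t}.$$
Together with $p\ge p^\circ$, this gives $p\ge cq_C$ for small times.

*Extension to $(0,T]$.* By Theorem 1.1, the bounds just proved place $p(t,\cdot,\cdot)$ between constant multiples of the BMVD densities at times $ct$ and $Ct$. The Chapman–Kolmogorov equation extends this comparison to $t\le T$. A second application of Theorem 1.1 gives (1.1). ∎
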